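\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Count}{\texttt{Count}}
\newcommand{\CountM}{\texttt{CountMin}}

\begin{document}
\title{Exponentially Faster Insertions and Deletions\\ for Turnstile Streaming Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that sketches of optimal size and $1/\poly(n)$ failure probability can process insertions and deletions in \emph{worst-case} $\poly(\log\log n)$ time, on a standard word RAM with word size $\Theta(\log n)$. For \emph{every} $k$, our algorithm uses $O(k\log n)$ words and has the guarantees of a \Count{} sketch with $\Theta(k)$ buckets for point queries, heavy hitters and $\ell_2$ norm estimation. The previous update time was $\log^{\Omega(1)}n$ for very small $k$ (Alman and Yu, SODA'20), and $O(\log n)$ in general. For $\ell_1$ point queries with constant accuracy, we obtain constant update time.

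The cost of a general increment is proportional to the number of ones in its binary expansion. For increments with many ones, a second algorithm supports point queries with update time $O(\log^{2/3+\eps}n)$, again for every $k$ and in $O(k\log n)$ words.

Finally, we give a \emph{non-adaptive} cell-probe algorithm that maintains any linear sketch of $O(\log n)$ words with $O(\sqrt{\log n})$ probes per update. Hence, the lower bound of Larsen, Nelson and Nguy\^en (STOC'15) for failure probability $1/\poly(n)$ is tight up to a factor of $O(\sqrt{\log\log n})$.
\end{abstract}

\section{Introduction}

A turnstile stream is a sequence of updates $(u,\Delta)$ to a vector $\nu\in\Z^n$, each of which adds $\Delta$ to $\nu_u$. The basic case $\Delta=\pm1$ describes a multiset under insertions and deletions. A streaming algorithm has to answer queries about $\nu$ while storing far fewer than $n$ numbers. The main tools for this are the \Count{} and \CountM{} sketches~\cite{AMS99,CCF04,CM05}. One \emph{row} of such a sketch hashes the coordinates into $k$ buckets and keeps a counter for each bucket, where $k$ determines the accuracy. A row gives a good answer with constant probability. To succeed with probability $1-1/\poly(n)$, one keeps $\Theta(\log n)$ rows.

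The resulting space, $O(k\log n)$ words, is optimal for $k$ up to a small power of $n$~\cite{JST11,JW13}. The resulting update time is $O(\log n)$, since an update changes a counter in every row. Larsen, Nelson and Nguy\^en~\cite{LNN15} asked whether this slowdown is necessary. They studied \emph{non-adaptive} algorithms, in which the cells probed by an update depend only on $u$ and on the random coins. For polylogarithmic space, they proved that such algorithms need $\Omega(\sqrt{\log n/\log\log n})$ probes per update. This bound applies even when $\Delta=\pm1$, because repeated updates to one index probe the same cells.

Alman and Yu~\cite{AY20} showed that adaptivity helps. They buffer the updates and apply them in batches by fast matrix multiplication. For $k=\log^{o(1)}n$, their update time on the word RAM is $\log^{2\omega/3-1+o(1)}n$. The exponent was $0.582$ at the time, and it is $1/2$ with the recent bound $\omega\le 9/4$~\cite{Ope26}. It is at least $1/3$ whatever the value of $\omega$. Their running time also grows linearly with $k$, so it gives no gain once $k\ge\sqrt{\log n}$. For general accuracy, $O(\log n)$ has remained the standard bound (see, e.g.,~\cite{LNNT16}).

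This leaves three questions. Can the update time be nearly constant? Can it be improved at every accuracy? And is the true non-adaptive complexity close to $\sqrt{\log n}$ or to $\log n$?

\subsection{Our results}

Our main theorem answers the first two questions for insertions and deletions. Let $\wt(\Delta)$ be the number of ones in the binary expansion of $|\Delta|$. Let $\tail_k(\nu)$ be the $\ell_2$ norm of $\nu$ after its $k$ largest entries, in absolute value, are set to zero.

\begin{theorem}\label{thm_main}
For every $1\le k\le n$, there is a turnstile algorithm on the standard word RAM with word size $\Theta(\log n)$ that
\begin{itemize}
\item uses $O(k\log n)$ words of space,
\item processes an update $(u,\Delta)$ in \emph{worst-case} time $\wt(\Delta)\cdot\poly(\log\log n)$,
\item given $u$, returns $\nu_u\pm\tail_k(\nu)/\sqrt k$ in $\poly(\log n)$ time, and
\item returns $(1\pm1/\sqrt k)\|\nu\|_2^2$ in $k\cdot\poly(\log n)$ time.
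\end{itemize}
All answers are correct with probability $1-1/\poly(n)$.
\end{theorem}

Thus the update time is $\poly(\log\log n)$ for $\Delta=\pm1$. The same holds for $|\Delta|\le\poly(\log n)$, and for increments of any magnitude that have $\poly(\log\log n)$ significant bits. Since $\tail_k(\nu)/\sqrt k\le\|\nu\|_1/k$, the theorem also gives the error bound of the \CountM{} sketch. As with the \Count{} sketch, one finds the $\ell_1$ or $\ell_2$ heavy hitters by querying every index. The price of the faster updates is that a point query takes a larger power of $\log n$ time than it does in the \Count{} sketch.

For polylogarithmic $k$, the method applies to any problem that is solved by taking the majority or median over rows.

\begin{theorem}\label{thm_generic}
Let $c$ be a constant, and let $2\le k\le\poly(\log n)$ be a power of two. Suppose that for every $\nu$, some functions $h:[n]\to[k]$ are declared \emph{bad}, and that a function drawn from any $c$-wise independent family is bad with probability at most $1/3$. Then one can sample $T=O(\log n)$ functions $h_j$ and maintain all sums $\sum_{u:h_j(u)=x}\nu_u$ such that
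\begin{itemize}
\item the space and update time are as in Theorem~\ref{thm_main},
\item the sums can be read out in $\poly(\log n)$ time, and
\item with probability $1-1/\poly(n)$, fewer than half of the $h_j$ are bad for the current $\nu$.
\end{itemize}
\end{theorem}

For $\ell_1$ error and constant accuracy, a simple special case of the method gives constant time.

\begin{theorem}\label{thm_const}
Let $\eps>0$ be a constant. For streams with $\Delta=\pm1$, there is a word RAM algorithm with $O(\log n)$ words of space and $O(1)$ worst-case update time that estimates $\|\nu\|_2$ and every $\nu_u$ within $\pm\eps\|\nu\|_1$. It draws $O(1)$ random words at the start. With probability $1-1/\poly(n)$, these words make all answers correct on all streams.
\end{theorem}

Fixing good words makes this algorithm deterministic. In contrast, a deterministic non-adaptive algorithm with the same space needs $\Omega(\log n)$ time~\cite{LNN15}.

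When $\Delta$ has $\Theta(\log n)$ ones, Theorem~\ref{thm_main} gives no gain, and we do not know whether $\poly(\log\log n)$ time is possible. For such increments we obtain a polynomial improvement at every accuracy.

\begin{theorem}\label{thm_dense}
For every constant $\eps>0$ and every $1\le k\le n$, the point queries of Theorem~\ref{thm_main} can be supported with $O(k\log n)$ words of space and worst-case update time $O(\log^{2/3+\eps}n)$, for arbitrary increments $|\Delta|\le\poly(n)$.
\end{theorem}

This is the only result of the paper that uses fast matrix multiplication. Our last theorem answers the third question.

\begin{theorem}\label{thm_nonad}
Let $p\le\poly(n)$ be a prime, and let $A\in\F_p^{m\times n}$ be a possibly random matrix with $m=O(\log n)$. There is a randomized \emph{non-adaptive} cell-probe algorithm that uses $O(\log n)$ cells, makes $O(\sqrt{\log n})$ probes per update in the worst case, and can output $A\nu$ at any time with probability $1-1/\poly(n)$.
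\end{theorem}

For large enough $p$, this covers point query, heavy hitters and $\ell_2$ norm estimation with constant accuracy and failure probability $1/\poly(n)$. Together with~\cite{LNN15}, it places their non-adaptive complexity between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\sqrt{\log n})$. In particular, the nearly logarithmic lower bound asked for in~\cite{LNN15} is false even for randomized non-adaptive algorithms.

\subsection{Our technique}

As in~\cite{AY20}, it suffices to process a batch of updates quickly. We assign each of the $T=\Theta(\log n)$ rows to one bit position of a word. Bitwise operations then run the same Boolean circuit on all rows at once, which is known as bit slicing~\cite{Bih97}. For unit updates, the task of a row is to compute a signed histogram, and a sorting network does this with a circuit of nearly linear size (compare packed sorting~\cite{AH97}). Two obstacles remain.

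The first is hashing. Evaluating $T$ independent hash functions on a batch is itself a matrix product in~\cite{AY20}. We give up independence between the rows. Instead, we use a single hash function that outputs the bits for all rows together, and that is $\Theta(T)$-wise independent across the \emph{indices}. Such a function can be evaluated on a batch by fast polynomial arithmetic, as in~\cite{KNPW11}. It still amplifies the success probability, because the event that a row fails is dominated by a nonnegative polynomial of constant degree. A product of $O(T)$ such polynomials has the same expectation as under full independence.

The second obstacle is that for large $k$, the $T$ bucket addresses of an update are too long even to write down. We let all rows share the high-order part of the address, so that each row needs only $O(\log\log n)$ bits of its own. Similar localization appears in~\cite{LNNT16,GMMP18}. We show that it preserves both guarantees of Theorem~\ref{thm_main} under our limited independence.

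For arbitrary increments, we take the sharing one step further. We divide the rows into $\sqrt T$ \emph{bands} of $\sqrt T$ rows. The rows of a band share the whole address except for a final choice among $O(\sqrt T)$ buckets. A band fails with probability $2^{-\Omega(\sqrt T)}$, which is just enough when there are $\sqrt T$ bands. The part of an update that belongs to one band now lies in a block of only $O(T)$ counters. It is therefore dense enough for rectangular matrix multiplication, regardless of $k$.

A non-adaptive algorithm cannot sweep through its memory to flush a buffer. In Theorem~\ref{thm_nonad}, each update flushes the buffer into the random cells associated with its own index. Some cells are missed and become out of date. We store the sketch in an expander code and repair these cells during later updates, in the spirit of fault-tolerant memories~\cite{Tay68,SS96}.

\subsection{Organization}

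Section~\ref{sec_prelim} collects the tools we use. Section~\ref{sec_sketch} analyzes the sketch and reduces its maintenance to a batch problem. Section~\ref{sec_sparse} proves Theorems~\ref{thm_main}, \ref{thm_generic} and~\ref{thm_const}. Section~\ref{sec_dense} proves Theorem~\ref{thm_dense}, and Section~\ref{sec_nonad} proves Theorem~\ref{thm_nonad}.

\section{Preliminaries}\label{sec_prelim}

\subsection{Notation}

Logarithms are in base two, $n$ is sufficiently large, and $\Ot$ hides factors of $\poly(\log\log n)$. The length of the stream and all increments are bounded by a fixed polynomial in $n$. The stream and the queries do not depend on the coins of the algorithm. A failure probability of $1/\poly(n)$ means $n^{-C}$ for any desired constant $C$, so by a union bound it suffices to analyze one query. Every counter is a $W$-bit integer in two's complement, where $W=\Theta(\log n)$. A $c$-wise independent hash function always has uniform values.

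\subsection{Model of Computation}

Except in Section~\ref{sec_nonad}, we use the word RAM with word size $w=\Theta(\log n)$, integer arithmetic, bitwise operations and shifts. The space bounds include the random seeds and all precomputed masks. These are prepared in $\poly(\log n)$ time before the stream begins, and the rest of the memory starts at zero.

\begin{proposition}[{\cite[Proposition~1]{AY20}, following~\cite{Ove83}}]\label{prop_batch}
Suppose a data structure of $S$ words can absorb any batch of at most $B$ items, which together fit in $O(S)$ words, in time $B\tau=\Omega(S)$ and space $O(S)$. Then it can accept items one at a time in worst-case time $O(\tau)$ and space $O(S)$. It can be brought up to date at any moment in time $O(B\tau)$.
\end{proposition}

The construction fills one buffer while it runs the batch algorithm on another, $O(\tau)$ steps at a time.

\begin{proposition}[\cite{BMM97}]\label{prop_perm}
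A fixed permutation of $L\le\poly(w)$ bits can be applied in time $\Ot(\lceil L/w\rceil)$, using $\Ot(\lceil L/w\rceil)$ words including precomputed masks.
\end{proposition}

\begin{proposition}[{see \cite[Chapters 8--10]{GG13}}]\label{prop_eval}
Let $m,d=\Theta(\log n)$. A polynomial of degree less than $d$ over $\F_{2^m}$ can be evaluated at $\lceil d/\log d\rceil$ points in $\Ot(d)$ time and $O(d)$ words.
\end{proposition}

This is the usual remainder tree algorithm. With this number of points, the tree holds $O(d)$ field elements, and a field operation takes $\Ot(1)$ time~\cite[Section~2]{AY20}.

\subsubsection{Bit slicing}

An array of $L$ integers of $\ell$ bits is stored in \emph{sliced} form if it is kept as $\ell$ strings of $L$ bits, called \emph{slices}, where slice $i$ holds bit $i$ of every entry. A Boolean gate can be applied to all entries in time $O(\lceil L/w\rceil)$. Hence, entrywise addition, subtraction, comparison and conditional exchange take time $O(\ell\lceil L/w\rceil)$. Entrywise multiplication and division take time $O(\ell^2\lceil L/w\rceil)$.

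\subsubsection{Rectangular matrix multiplication}

Let $\omega(\kappa)$ be the exponent of the bilinear rank, over $\mathbb{Q}$, of multiplying an $N\times N^\kappa$ matrix by an $N^\kappa\times N$ matrix. We use the following extension of the bound $\omega\le9/4$.

\begin{proposition}[{\cite[Corollary~1.2]{Uzn26}; see \cite{ABZ26} for arbitrary fields}]\label{prop_omega}
For every $\kappa\ge1$, we have $\omega(\kappa)\le1+\kappa+1/(4\kappa)$.
\end{proposition}

\section{The Sketch and Its Batch Problem}\label{sec_sketch}

\subsection{A Nested Count Sketch}

Let $T=\Theta(\log n)$ be a power of four, and let $k_0,k_1,k_2$ and $\rho\le T$ be powers of two. The sketch has $T$ rows, divided into bands of $\rho$ consecutive rows. Every index $u$ has a random \emph{label}, which consists of
\begin{itemize}
\item one value $g(u)\in[k_0]$,
\item a value $f_b(u)\in[k_1]$ for every band $b$, and
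\item a value $h_j(u)\in[k_2]$ and a sign $s_j(u)\in\{\pm1\}$ for every row $j$.
\end{itemize}
Each label is uniform over all possibilities, and the labels of any $2T$ indices are independent.

Every row has $k_0k_1k_2$ counters. In row $j$ of band $b$, index $u$ is sent to the counter $(g(u),f_b(u),h_j(u))$. A counter holds the sum of $s_j(u)\nu_u$ over the indices sent to it. Row $j$ estimates $\nu_u$ by $s_j(u)$ times the counter of $u$, and it estimates $\|\nu\|_2^2$ by the sum of the squares of its counters. The sketch returns the lower median of the $T$ estimates.

\begin{lemma}\label{lem_acc}
Suppose that
\begin{enumerate}
\item[(i)] $k_0k_1k_2\ge128k$,
\item[(ii)] $k_0=1$ or $k_1k_2\ge64T^2$, and
\item[(iii)] $k_0k_1=1$ or $k_2\ge64\rho$.
\end{enumerate}
For fixed $\nu$ and $u$, the estimate of $\nu_u$ has error at most $\tail_k(\nu)/\sqrt k$, except with probability $2^{-T}$. If $\rho=1$, then the estimate of $\|\nu\|_2^2$ has error at most $\|\nu\|_2^2/\sqrt k$, except with probability $2^{-T}$.
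\end{lemma}

\begin{proof}
Assume $\nu\ne0$. For an unordered pair $e=\{v,v'\}$ of distinct indices, let $s_j(e)=s_j(v)s_j(v')$. Let $\chi_j(e)\in\{0,1\}$ indicate that $e$ \emph{collides} in row $j$, i.e., that $v$ and $v'$ are sent to the same counter. For both queries, the error of row $j$ has the form
\[
Z_j=\sum_e c_e\,s_j(e)\,\chi_j(e),
\]
and we want it to be at most a threshold $\theta$ in absolute value.
\begin{itemize}
\item For the point query, $c_{\{u,v\}}=\nu_v$, and $c_e=0$ if $u\notin e$. We take $\theta=\tail_k(\nu)/\sqrt k$. If the tail is zero, we take $\theta=1/2$ instead, which suffices because the errors are integers.
\item For the norm, $c_{\{v,v'\}}=2\nu_v\nu_{v'}$ and $\theta=\|\nu\|_2^2/\sqrt k$.
\end{itemize}
Let $a_e=\min\{1,c_e^2/\theta^2\}$. In both cases,
\begin{equation}\label{eq_weight}
\sum_e a_e\le2k.
\end{equation}
Indeed, for the point query, the $k$ largest coordinates contribute at most $k$, and so does the tail. For the norm, we have $\sum_ec_e^2\le2\|\nu\|_2^4$.

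Define
\[
P_j=\sum_{e:|c_e|>\theta}\chi_j(e)+\frac1{\theta^2}\Big(\sum_{e:|c_e|\le\theta}c_e\,s_j(e)\,\chi_j(e)\Big)^2 .
\]
Then $P_j\ge0$, and $|Z_j|>\theta$ implies $P_j\ge1$. Fix a set $J$ of $T/2$ rows. The probability that $|Z_j|>\theta$ for all $j\in J$ is at most $\E\prod_{j\in J}P_j$.

Each $P_j$ is a sum of terms that depend on at most four labels. The product is therefore a sum of terms that depend on at most $2T$ labels, and we may compute its expectation as if all labels were independent. Averaging over the signs removes the cross terms in every square, so
\[
\E\prod_{j\in J}P_j=\E\prod_{j\in J}\sum_ea_e\chi_j(e)
=\sum_{(e_j)_{j\in J}}\Big(\prod_{j\in J}a_{e_j}\Big)\Pr\big[\chi_j(e_j)=1\text{ for all }j\in J\big].
\]

We bound this sum one row at a time. Fix pairs of positive weight for the rows of $J$ before $j$, and condition on their collisions. View these pairs as the edges of a graph. A uniformly random function, conditioned on being constant along the edges of a graph, takes independent uniform values on the connected components. Applying this to $g$ and to the function $f_b$ of the current band leaves three cases for a pair $e$ in row $j$.
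\begin{enumerate}
\item If the ends of $e$ are not connected by earlier pairs, then $e$ collides with probability $1/(k_0k_1k_2)$.
\item If they are connected, but not by earlier pairs of the current band, then the probability is $1/(k_1k_2)$. The earlier pairs touch fewer than $T$ indices, so there are at most $T^2/2$ such pairs $e$.
\item If they are connected by earlier pairs of the current band, then the probability is $1/k_2$. When $\rho=1$, there is no such $e$. For the point query, the pairs of positive weight form a star. Such a pair must then be one of the earlier pairs of the band, so there are fewer than $\rho$ of them.
\end{enumerate}
If $k_0=1$, the second case has the same probability as the first, and we count it there. If $k_0k_1=1$, we do the same with the third case. By~\eqref{eq_weight}, the bound $a_e\le1$, and conditions (i)--(iii),
\[
\sum_e a_e\Pr[\chi_j(e)=1\mid\text{earlier collisions}]\le\frac1{64}+\frac1{128}+\frac1{64}<\frac1{16}.
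\]
Hence, $\E\prod_{j\in J}P_j\le16^{-T/2}$. If the median has error greater than $\theta$, then so do at least $T/2$ rows. A union bound over $J$ gives failure probability at most $2^T\cdot16^{-T/2}=2^{-T}$.
\end{proof}

\subsection{Reduction to a Batch Problem}

Let $G=k_1k_2$, and assume $2\le G\le\poly(\log n)$ and $k_0\le\poly(n)$. A \emph{group} consists of the $GT$ counters with a given first coordinate. An update to $u$ affects only the group $g(u)$. We store the values $h_j(u)$ and $s_j(u)$ sliced across the rows, and the values $f_b(u)$ sliced across the bands. A label then occupies $O(\log T)$ words. Let
\[
B=\lceil GT/\log T\rceil ,
\]
so that $B$ labelled updates fit in $O(GT)$ words.

\begin{center}
\parbox{0.9\textwidth}{{\bf Group-Update:} Given the counters of one group, and at most $B$ updates to this group together with their labels, apply the updates to the counters.}
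\end{center}

\begin{lemma}\label{lem_reduce}
Suppose Group-Update can be solved in time $B\tau$ and $O(GT)$ words. Then the sketch can be maintained in $O(k_0GT)$ words with worst-case update time $O(\tau)+\Ot(1)$. In $\poly(\log n)$ time, one can compute any label and bring any group up to date. This holds with $cT$-wise independent labels for any constant integer $c$.
\end{lemma}

\begin{proof}
Choose $m=\Theta(\log n)$ with $m\ge\max\{T,\log n,\log k_0\}$, and identify $[n]$ with a subset of $\F_{2^m}$. Sample $2+\log G$ independent uniform polynomials of degree less than $d=cT$ over this field. They take $O(T\log G)=O(GT)$ words.

We read the label of $u$ from the values of these polynomials at $u$. The first $\log k_0$ bits of one value give $g(u)$. The first $T$ bits of another give the signs. Each remaining value gives one of the $\log k_2$ slices of the $h_j(u)$, or one of the $\log k_1$ slices of the $f_b(u)$. The labels are thus uniform and $cT$-wise independent.

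Divide the stream into rounds of $\lceil d/\log d\rceil$ updates. The updates received in one round are labelled during the next round, using Proposition~\ref{prop_eval}. Spread evenly over the round, this costs $\Ot(1)$ per update. During the round after that, the labelled updates are handed to their groups, one for each update that arrives. This pipeline uses $O(T)$ words.

Every group runs its own copy of Proposition~\ref{prop_batch} in $O(GT)$ words, where we may assume $\tau\ge\log T$. A group works only when it receives an update, and it then spends $O(\tau)$ time. To bring a group up to date, we push the $O(T)$ pending updates through the pipeline and flush the buffers of that group.
\end{proof}

For Theorems~\ref{thm_main} and~\ref{thm_dense}, let $K$ be the smallest power of two that is at least $128k$, and set
\begin{equation}\label{eq_param}
G=\min\{K,64T^2\},\qquad k_0=K/G.
\end{equation}
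Conditions (i) and (ii) then hold, and the space is $O(KT)=O(k\log n)$. The two theorems split $G$ into $k_1k_2$ in different ways.

\section{Insertions and Deletions}\label{sec_sparse}

In this section, $\rho=k_1=1$ and $k_2=G$. For each $x\in[G]$, the $T$ counters of a group with last coordinate $x$ are stored as one sliced array. We use the following lemma, which is proved in the next subsection.

\begin{lemma}\label{lem_sort}
With these parameters, if all increments have the form $\pm2^e$, then Group-Update can be solved in $\Ot(B)$ time and $O(GT)$ words.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We use the parameters in~\eqref{eq_param}. Condition (iii) holds because $k_2\ge128$. Lemma~\ref{lem_acc} gives both error guarantees when $T$ is a sufficiently large multiple of $\log n$.

We split an update $(u,\Delta)$ into $\wt(\Delta)$ updates of the form $(u,\pm2^e)$, finding each $e$ by binary search. By Lemmas~\ref{lem_reduce} and~\ref{lem_sort}, each of these takes $\Ot(1)$ time in the worst case.

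For a point query, we compute the label of $u$, bring the group $g(u)$ up to date, and read the $T$ relevant counters bit by bit. For a norm query, we do this for all counters, one group at a time, and accumulate the sum of squares of every row.
\end{proof}

\subsection{Sorting in All Rows at Once}

\begin{proof}[Proof of Lemma~\ref{lem_sort}]
Let $\ell=\lceil\log(B+1)\rceil=\Theta(\log T)$, and round $W$ up to a multiple of $\ell$. Consider an update $(u,\sigma2^e)$ with $\sigma=\pm1$, and write $e=i\ell+e'$ with $0\le e'<\ell$. In row $j$, we represent it by a record with
\[
\text{key }(h_j(u),i)\qquad\text{and value }\sigma\, s_j(u)\,2^{e'}.
\]
There are $GW/\ell=O(B)$ possible keys. Let $z_{j,x,i}$ be the sum of the values with key $(x,i)$ in row $j$. Our task is to add $\sum_i2^{i\ell}z_{j,x,i}$ to counter $x$ of row $j$.

Any sum of values has absolute value less than $2^{2\ell}$, so records of $O(\ell)$ bits suffice. We store the $T$ records of an update in $O(\ell)$ slices, which we obtain from its label in $O(\ell)$ time. We then perform the following steps in all rows simultaneously.
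\begin{enumerate}
\item For every possible key, add a \emph{marker} record with that key and value zero.
\item Sort the records by key, placing each marker after the other records with its key.
\item Replace every value by the sum of all values up to and including its position.
\item Sort again, placing the markers first, in the order of their keys.
\item Replace the values of the markers by their consecutive differences, leaving the first one unchanged.
\end{enumerate}
After step 3, a marker holds the sum of all values whose key is at most its own. After step 5, the marker of $(x,i)$ therefore holds $z_{j,x,i}$ in row $j$. Its position is the same in every row.

We sort with Batcher's network~\cite{Bat68}, which makes $O(B\log^2B)$ comparisons between positions that do not depend on the data. Each comparison, conditional exchange or addition is one operation on sliced arrays of length $T$, and takes $O(\ell)$ time. The five steps thus take $O(B\ell\log^2B)=\Ot(B)$ time. They run in place, in $O(B\ell)=O(GT)$ words.

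Finally, for each $x$, we scan the sliced counters in blocks of $\ell$ bits, starting with the least significant block. To block $i$, we add $z_{j,x,i}$ and a signed carry. We keep the low $\ell$ bits, and carry the rest to the next block. The carry has $O(\ell)$ bits, so this takes $O(W)$ time for each $x$, and $O(GW)=\Ot(B)$ time in total.
\end{proof}

\subsection{Amplification for General Sketches}

The analysis behind Theorem~\ref{thm_generic} combines the duality between limited independence and sandwiching polynomials~\cite{Baz09} with the tail bound method of~\cite{SSS95}.

\begin{proof}[Proof of Theorem~\ref{thm_generic}]
Take $k_0=k_1=\rho=1$ and $k_2=k$, replace all signs by $+1$, and use $cT$-wise independent labels. Lemmas~\ref{lem_reduce} and~\ref{lem_sort} give the space and time bounds.

Fix $\nu$. Maximizing the probability of a bad function over all $c$-wise independent distributions on $[k]^n$ is a finite linear program. Its value is at most $1/3$. By duality, there is a function $P:[k]^n\to\mathbb{R}$ such that
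\begin{itemize}
\item $P$ is a sum of functions of at most $c$ coordinates each,
\item $P\ge0$ everywhere, and $P\ge1$ on the bad functions, and
\item $\E P\le1/3$ under the uniform distribution.
\end{itemize}
For a set $J$ of rows, $\prod_{j\in J}P(h_j)$ is a sum of terms that depend on at most $cT$ labels. Its expectation is therefore the same as for independent uniform functions $h_j$. Hence, all rows of $J$ are bad with probability at most $3^{-|J|}$.

Let $Y$ be the number of bad rows, and let $s=\lfloor T/10\rfloor$. Then
\[
\Pr[Y\ge T/2]\le\frac{\E\binom Ys}{\binom{T/2}s}\le3^{-s}\prod_{i=0}^{s-1}\frac{T-i}{T/2-i}\le3^{-s}(9/4)^s=(3/4)^s.
\]
This is $1/\poly(n)$ when $T$ is a sufficiently large multiple of $\log n$.
\end{proof}

\subsection{Constant Update Time}

For $\ell_1$ error, we use the incoherent matrix sketch of~\cite{NNW14}, which needs neither sorting nor high independence.

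\begin{proof}[Proof of Theorem~\ref{thm_const}]
Assume $\eps<1$. Draw $a,b$ uniformly from $\{0,\dots,2^{2T}-1\}$, and let $s(u)\in\{\pm1\}^T$ be given by the top $T$ bits of $(au+b)\bmod2^{2T}$. These vectors are pairwise independent and uniform~\cite{Die96}, and each can be computed in $O(1)$ time. Let $T$ be a sufficiently large multiple of $\eps^{-4}\log n$. By Hoeffding's inequality and a union bound, with probability $1-1/\poly(n)$,
\[
|\langle s(u),s(v)\rangle|\le\eps^2T\qquad\text{for all }u\ne v.
\]
In this case, for every $\nu$, the vector $y=\sum_u\nu_us(u)$ satisfies
\[
\langle s(u),y\rangle/T=\nu_u\pm\eps^2\|\nu\|_1
\qquad\text{and}\qquad
\|y\|_2^2/T=\|\nu\|_2^2\pm\eps^2\|\nu\|_1^2 .
\]
This gives both estimates.

We store $y$ in sliced form. A batch of $B'\le T$ updates adds $B'$ sign vectors, each of which is one slice. We count the $+1$'s in every row with a balanced binary tree of sliced adders. An adder at height $i$ costs $O(i)$, so the total time and space are $\sum_iO(iT/2^i)=O(T)$. We then add twice the count minus $B'$ to $y$, in $O(W)=O(T)$ time. Proposition~\ref{prop_batch} completes the proof.
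\end{proof}

\section{Arbitrary Increments}\label{sec_dense}

We need to multiply small rectangular matrices with the full speedup of a factor $w$ and with little working space. The following lemma is proved in Section~\ref{sec_mm}. Matrices are stored in sliced form, with their entries in any fixed order.

\begin{lemma}\label{lem_mm}
Fix a rational $\kappa\ge1$ and a constant $0<\eta<1/3$. There is an integer $N=\Theta(w^{1-\eta})$, with $N^\kappa$ an integer, such that an $N\times N^\kappa$ matrix and an $N^\kappa\times N$ matrix with entries in $\{-1,0,1\}$ can be multiplied over $\Z$ in $\Ot(N^{\omega(\kappa)+\eta}/w)$ time and $\Ot(N^{1+\kappa}/w)$ words.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_dense}]
We use the parameters in~\eqref{eq_param}, together with
\[
k_2=\min\{G,64\sqrt T\},\qquad k_1=G/k_2,\qquad t=k_2/64,\qquad\rho=T/t.
\]
There are $t\le\sqrt T$ bands. If $k_2=64\sqrt T$, then $k_2=64\rho$. Otherwise $k_2=G=K$, and so $k_0k_1=1$. Thus condition (iii) holds, and Lemma~\ref{lem_acc} gives the error guarantee. By Lemma~\ref{lem_reduce}, it remains to solve Group-Update in time $O(Bw^{2/3+\eps})$ and $O(GT)$ words. Here we store the counters as ordinary integers.

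Fix a rational $0<\eta<\min\{\eps/5,1/3\}$. Let $\beta$ be the largest multiple of $\eta$ in $[0,1/2]$ with $T^\beta\le t$, so that $t\le T^{\beta+\eta}$. There are only constantly many possible values of $\beta$. Apply Lemma~\ref{lem_mm} with $\kappa=1+\beta$, and let $L=N^\kappa$. Then $L=O(T^{1+\beta})=O(k_2T)$.

We process the bands one at a time. For band $b$, we distribute the updates into $k_1$ lists according to $f_b(u)$. This takes $\Ot(B)$ time and $O(GT)$ words. We cut each list into \emph{chunks} of $L$ updates, padding the last chunk with zero updates. Since $k_1L=O(GT)=\Ot(B)$, the number of chunks is at most $B/L+k_1=\Ot(B/L)$.

Within this band, the updates $(u_1,\Delta_1),\dots,(u_L,\Delta_L)$ of a chunk all lie in the same block of $k_2\rho=64T$ counters. Index these counters by pairs $(x,j)$, where $x\in[k_2]$ and $j$ is a row of the band. Define a $64T\times L$ matrix $X$ and an $L\times W$ matrix $Y$ by
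\[
X[(x,j),i]=\mathrm{sign}(\Delta_i)\,s_j(u_i)\cdot\mathbf{1}[h_j(u_i)=x],
\qquad
Y[i,l]=\text{bit $l$ of }|\Delta_i|.
\]
As in~\cite{AY20}, the amount to be added to counter $(x,j)$ is $\sum_l2^l(XY)[(x,j),l]$.

A column of $X$ can be produced in $\Ot(1)$ time. From each slice of the values $h_j(u_i)$, we cut out the $\rho$ bits of the band and repeat them $k_2$ times by doubling. We compare the result bitwise with a fixed mask whose $x$-th segment is filled with the corresponding bit of $x$. The conjunction of these $\log k_2$ comparisons marks the nonzero entries. Their signs are obtained by repeating the slice of signs in the same way.

Cut $X$ into strips of $N$ rows and $Y$ into strips of $N$ columns, padding with zeros. We handle the $O(w^{2\eta})$ pairs of strips one at a time. For each pair, we write down the two strips in $\Ot(L)$ time, and multiply them by Lemma~\ref{lem_mm}, with the output in row-major order. The product has $O(\log w)$ slices. In each slice, a row is a string of $N$ bits, which we read as a binary integer. The contribution of this row to its counter is a signed sum of $O(\log w)$ shifted copies of these integers. Thus the counters are updated in $\Ot(N)$ time.

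The working space for a pair of strips is $\Ot(NL/w)=\Ot(Lw^{-\eta})=O(GT)$. By Proposition~\ref{prop_omega} and $N\le w$, the time for a pair is
\[
\Ot\big(L+N^{\omega(\kappa)+\eta}/w\big)\le\Ot\big(L\,w^{1/(4\kappa)+\eta}\big).
\]
Multiplying by the numbers of bands, chunks and pairs, the total time is
\[
\Ot\big(B\,t\,w^{1/(4\kappa)+3\eta}\big)\le\Ot\big(B\,w^{\beta+\frac1{4(1+\beta)}+4\eta}\big).
\]
The function $\beta+\frac1{4(1+\beta)}$ is increasing on $[0,1/2]$, and equals $2/3$ at $\beta=1/2$. This proves the theorem.
\end{proof}

\begin{remark}
The exponent drops to $1/2+\eps$ if we allow $k\log^{O(1/\eps)}n$ words. To see this, enlarge each batch to $B=GT^\kappa$ updates for an integer $\kappa=\Theta(1/\eps)$, and use this $\kappa$ in Lemma~\ref{lem_mm}. The time per update is again $\Ot(t\,w^{1/(4\kappa)+3\eta})$.
\end{remark}

\subsection{Word-Parallel Matrix Multiplication}\label{sec_mm}

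Alman and Yu stop the recursion of a fast algorithm at a base case that one integer multiplication can solve. We instead run the last levels of the recursion in parallel inside a word.

\begin{proof}[Proof of Lemma~\ref{lem_mm}]
By the definition of $\omega(\kappa)$, there are constant integers $p\ge2$ and $q=p^\kappa$ such that the $p\times q\times p$ product has rank $r\le p^{\omega(\kappa)+\eta}$ over $\mathbb{Q}$. Necessarily, $r\ge pq\ge p^2$. After clearing denominators, we obtain integer matrices $U,V,Z$ and an integer $c\ge1$ such that
\[
Z(Ux\circ Vy)=c\cdot xy .
\]
Here matrices $x$, $y$ and $xy$ are written as vectors, and $\circ$ is the entrywise product in $\Z^r$.

Let $N=p^d$ be the largest power of $p$ that is at most $w^{1-\eta}$. By Proposition~\ref{prop_perm}, we may reorder the entries according to the recursive block structure. The inputs $x,y$ then lie in $(\Z^{pq})^{\otimes d}$, and
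\[
Z^{\otimes d}\big(U^{\otimes d}x\circ V^{\otimes d}y\big)=c^d\cdot xy .
\]
We evaluate the left side and divide by $c^d$ at the end. All intermediate integers have absolute value $2^{O(d)}=\poly(w)$, so $O(\log w)$ slices suffice.

Let $d_0=\lfloor\log_rw\rfloor$. We have $d_0\le d$, because $r^d\ge N^2\ge w$. For a subproblem with $i>d_0$ tensor factors, we make the usual $r$ recursive calls, one at a time. Forming their inputs and accumulating their outputs takes $O(1)$ linear combinations of contiguous blocks, and hence $\Ot(1+(pq)^i/w)$ time.

For a subproblem with $d_0$ factors, we pad $U,V,Z$ with zeros to $r\times r$ matrices. We use Proposition~\ref{prop_perm} to spread each input over an array indexed by $[r]^{d_0}$. Since $r^{d_0}\le w$, every slice of this array fits in one word. Applying an $r\times r$ matrix along one axis takes $r^2$ steps. Each step masks the positions with a given coordinate on that axis, shifts them to another coordinate, multiplies them by a constant, and adds them to the result. We apply $U$ and $V$ along all $d_0$ axes, multiply entrywise, apply $Z$ along all axes, and compact the output. This takes $\Ot(1)$ time.

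Since $pq\le r$ and $r^{d_0}>w/r$, the total time is
\[
\sum_{i=d_0}^dr^{d-i}\cdot\Ot\big(1+(pq)^i/w\big)=\Ot(r^d/w)\le\Ot(N^{\omega(\kappa)+\eta}/w).
\]
Only one subproblem per level is active at any time, and their sizes decrease geometrically. The space is therefore $\Ot((pq)^d/w)=\Ot(N^{1+\kappa}/w)$.
\end{proof}

\section{Non-Adaptive Updates}\label{sec_nonad}

In this section, we work in the cell-probe model of~\cite{LNN15}. The coins are tossed before the stream begins and can be read for free, and only probes to $w$-bit cells are counted. The set of cells probed by $(u,\Delta)$ must be a function of $u$ and the coins.

By adding zero rows to $A$, we may assume $m=\Theta(\log n)$. Let $N=2m$. There are constants $d$ and $\alpha>0$ for which the following bipartite graph exists~\cite{SS96}. It has $N$ \emph{positions} of degree $d$ and $m$ \emph{checks} of degree $2d$, and every set $E$ of at most $\alpha N$ positions has at least $3d|E|/4$ neighbors.

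Call $j\in E$ \emph{repairable} if it has a check that is adjacent to no other position of $E$. If $|E|\le\alpha N$, then at least $2\cdot3d|E|/4-d|E|=d|E|/2$ checks have exactly one neighbor in $E$. Hence,
\begin{equation}\label{eq_repair}
\text{if }|E|\le\alpha N,\text{ then at least half of the positions in $E$ are repairable.}
\end{equation}
A \emph{codeword} is a vector in $\F_p^N$ whose entries sum to zero around every check. The codewords form a space of dimension at least $m$, so we can fix an injective linear map $\mathrm{Enc}$ from $\F_p^m$ into this space. By~\eqref{eq_repair}, every nonzero codeword has more than $\alpha N$ nonzero entries.

\begin{proof}[Proof of Theorem~\ref{thm_nonad}]
Let $r=\lceil C\sqrt{\log n}\rceil$ for a large constant $C$. We divide the stream into \emph{windows}, ending a window as soon as it contains $r$ distinct indices. The windows do not depend on the coins. During a window, let $f$ be the encoded sketch of the previous window, and let $z$ be the encoded sketch of all windows before that. Both are codewords, and both are initially zero.

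The memory has one cell for each of the $N$ positions. It also has $O(r)$ \emph{shared} cells, which store
\begin{itemize}
\item the distinct indices of the current window, each with its total increment modulo $p$,
\item the same list for the previous window, which determines $f$, and
\item two sets $E,D\subseteq[N]$ of \emph{stale} and \emph{done} positions, as bit masks. Both are initially empty.
\end{itemize}
We maintain the following invariant: cell $j$ holds $z_j+f_j$ if $j\in D$, and it holds $z_j$ if $j\notin D\cup E$. In particular, for $j\notin E$, both $z_j$ and $z_j+f_j$ can be computed from cell $j$ and the shared cells.

The coins assign to every index $u$ a list of $r$ independent uniform positions. An update to $u$ probes the shared cells, the positions in this list, and all positions that share a check with one of them. These $O(r)$ cells depend only on $u$ and the coins. The update proceeds as follows.
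\begin{enumerate}
\item \emph{Visit} each position $j$ in the list of $u$.
\begin{itemize}
\item If $j\notin E$, write $z_j+f_j$ to cell $j$, and add $j$ to $D$.
\item If $j\in E$ is repairable, take a check of $j$ whose other positions are outside $E$. Since $z+f$ is a codeword, these positions determine $z_j+f_j$. Write this value to cell $j$, and add $j$ to $D$. The set $E$ is not changed.
\end{itemize}
\item Add $(u,\Delta)$ to the list of the current window, merging it with any earlier entry for $u$.
\item If this ends the window, make its list the previous list and start an empty one. Set $E\leftarrow[N]\setminus D$, and then $D\leftarrow\emptyset$.
\end{enumerate}
Step 3 replaces $z$ by $z+f$, so all three steps preserve the invariant.

The $r$ distinct indices of a complete window visit $r^2$ independent uniform positions. The probability that more than $\alpha N/2$ positions remain unvisited is at most
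\[
2^N(1-\alpha/2)^{r^2}.
\]
For large $C$, a union bound shows that with probability $1-1/\poly(n)$, this happens in no window. We claim that in this case, $|E|\le\alpha N$ at all times. Indeed, a position that is not done at the end of a window was either unvisited, or was stale and not repairable. By induction and~\eqref{eq_repair}, the new stale set has size at most $\alpha N/2+|E|/2\le\alpha N$.

To answer a query, we read the whole memory. This gives $z_j$ for every $j\notin E$. Distinct codewords differ in more than $\alpha N$ positions, so these values determine $z$. We invert $\mathrm{Enc}$ and add the sketches of the two stored windows to obtain $A\nu$.
\end{proof}

\end{document}
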